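\documentclass[a4paper,10pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{loanthm}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newtheorem*{convention}{Convention}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\hZ}{\widehat{\mathbb{Z}}}
\newcommand{\hD}{\widehat{\Delta}}
\newcommand{\hG}{\widehat{\Gamma}}
\newcommand{\hF}{\widehat{F}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\hs}{\mathfrak{h}}
\newcommand{\inv}{^{-1}}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\cl}[1]{\overline{#1}}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ind}{ind}

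\title{Conjugacy separability for atoroidal automorphisms of free groups.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An element of a group is called conjugacy distinguished if finite quotients tell it apart from every element outside its conjugacy class. In a finitely generated virtually abelian group all elements have this property, and even the size of the required quotients is known. Much less is known about $\Out(F)$, where $F$ is a free group of rank at least three. For an irreducible atoroidal element, earlier work shows that the actions on the finite quotients of $F$ leave only finitely many irreducible conjugacy classes as candidates.

We prove that every atoroidal element of $\Out(F)$, irreducible or not, is conjugacy distinguished by its actions on the finite characteristic quotients of $F$, and similarly for $\Aut(F)$. This follows from a rigidity theorem for isomorphisms between profinite completions of hyperbolic free-by-cyclic groups. The same theorem shows that a hyperbolic free-by-cyclic group with first Betti number one is determined, among free-by-cyclic groups, by its finite quotients.
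\end{abstract}

\section{Introduction}

Two elements of a group $H$ with non-conjugate images in a finite quotient are not conjugate in $H$. We call $h\in H$ conjugacy distinguished if every element that is not conjugate to $h$ can be recognised in this way, and we call $H$ conjugacy separable if this holds for all $h$. In a finitely presented group, one can decide which elements are conjugate to a given conjugacy distinguished element \cite{Mos}. Free groups and virtually polycyclic groups are conjugacy separable, whereas $\GL_n(\ZZ)$ is conjugacy separable only for $n\leq 2$, see \cite{LLM,Ste}.

Following the work of Bou-Rabee on residual finiteness \cite{BR}, Lawton, Louder and McReynolds \cite{LLM} measured conjugacy separability by a function $\mathrm{Conj}_H$, which records the order of the quotients that are needed. Der\'e and Vandeputte \cite{DV} determined this function for all finitely generated virtually abelian groups. For some central examples, however, one does not know whether it takes finite values.

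The outer automorphism group of a finitely generated free group $F$ is such an example. It is residually finite \cite{Gro}, but to our knowledge its conjugacy separability is open in every rank at least three. Its natural finite quotients come from the maps $\Out(F)\to\Out(F/K)$, with $K$ a characteristic subgroup of finite index. Recall that $f\in\Out(F)$ is atoroidal if no positive power of $f$ fixes a non-trivial conjugacy class. Equivalently, the group $F\rtimes_f\ZZ$ is hyperbolic \cite{Bri}. Liu \cite{Liu} showed that a mapping class of a surface is determined up to finitely many conjugacy classes by its finite quotient actions, and Hughes and Kudlinska obtained the following analogue.

\begin{loanthm}[\cite{HK}]
Let $f\in\Out(F)$ be irreducible and atoroidal. The irreducible elements of $\Out(F)$ that are conjugate to $f$ in $\Out(\hF)$ form finitely many conjugacy classes.
\end{loanthm}

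Our main result removes both the finite ambiguity and the irreducibility.

\begin{theorem}\label{thm:main}
Let $F$ be a finitely generated free group and let $f,g\in\Out(F)$ be non-conjugate, with $f$ atoroidal. Then there is a characteristic subgroup $K$ of finite index in $F$ such that $f$ and $g$ have non-conjugate images in $\Out(F/K)$. The same holds with $\Aut$ in place of $\Out$, for automorphisms whose outer class is atoroidal.
\end{theorem}

In particular this gives a new solution of the conjugacy problem for atoroidal elements, first solved by Dahmani \cite{Dah}. Theorem \ref{thm:main} follows from Theorem \ref{thm:rigid}, which describes isomorphisms between profinite completions of free-by-cyclic groups and is stated in Section \ref{sec:strategy}. Another consequence is that hyperbolic free-by-cyclic groups with first Betti number one are profinitely rigid among free-by-cyclic groups. For irreducible monodromies, this was known up to finite ambiguity \cite{HK}. The corresponding rigidity for lattices in $\mathrm{PSL}(2,\mathbb{C})$ was recently proved by Xu \cite{Xu}; we do not use that result.

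We do not treat automorphisms with a periodic conjugacy class, so the conjugacy separability of all of $\Out(F)$ is left open. Our proof also uses compactness, and gives no explicit bound for the index of $K$.

Section \ref{sec:prelim} collects the results that we quote. Section \ref{sec:strategy} states Theorem \ref{thm:rigid}, outlines its proof and derives the consequences. The four remaining sections carry out the proof, the main new step being in Section \ref{sec:pairs}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Separability}

We write $\widehat H$ for the profinite completion of a finitely generated residually finite group $H$, and a bar denotes closure in $\widehat H$. A subset $X\subset H$ is \textbf{separable} if $\cl X\cap H=X$. The power $h^n$ is defined for all $h\in\widehat H$ and $n\in\hZ$. We will use that $\hZ/\ZZ$ is torsion-free.

For a free group $F$, let $K_n$ be the intersection of its subgroups of index at most $n$. The groups $\Aut(\hF)$ and $\Out(\hF)$ are the inverse limits of the finite groups $\Aut(F/K_n)$ and $\Out(F/K_n)$, see \cite[Section 3]{Liu}.

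\begin{loanthm}[\cite{Fri}]\label{thm:fried}
A monic reciprocal real polynomial $p$, none of whose roots is a root of unity, is determined by the numbers $\prod_{p(a)=0}|a^n-1|$ for $n\geq1$.
\end{loanthm}

This theorem is used in the same way as below in \cite{Uek,HK}.

\begin{lemma}\label{lem:trace}
Let $P,Q\in\GL_d(\ZZ)$ and $\mu\in\hZ^\times$. If $P$ is conjugate to $Q^\mu$ in $\GL_d(\hZ)$, then $\tr(P+P\inv)=\tr(Q+Q\inv)$.
\end{lemma}
\begin{proof}
Modulo any integer, each of $Q$ and $Q^\mu$ is a power of the other. So $(Q^{\mu n}-1)^j$ and $(Q^n-1)^j$ have the same kernel and the same image on $\hZ^d$. The kernels of $(P^n-1)^d$ and $(Q^n-1)^d$ therefore have the same rank for every $n$, and every root of unity has the same multiplicity as an eigenvalue of $P$ and of $Q$. Factoring out these kernels for a sufficiently divisible $n$, we may assume that no eigenvalue is a root of unity.

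Now $|\det(P^n-1)|$ is the order of the cokernel of $P^n-1$ on $\hZ^d$, so it equals $|\det(Q^n-1)|$. By Theorem \ref{thm:fried}, the matrices $P\oplus P\inv$ and $Q\oplus Q\inv$ have the same characteristic polynomial.
\end{proof}

\subsection{Hyperbolic free-by-cyclic groups}

A \textbf{free-by-cyclic} group is a semi-direct product $\Delta=F\rtimes\gen t$, with $F\neq1$ free of finite rank and $t$ of infinite order. Its completion is $\hF\rtimes\hZ$. We write $\deg$ for the projections $\Delta\to\ZZ$ and $\hD\to\hZ$, and call this the \textbf{degree}. If $\Delta$ is hyperbolic, then no element outside $F$ commutes with a non-trivial element of $F$. Moreover, every non-trivial element lies in a unique maximal cyclic subgroup, which is malnormal.

\begin{loanthm}\label{thm:facts}
Let $\Delta$ be a hyperbolic free-by-cyclic group.
\begin{enumerate}
\item[(a)] It acts freely and cocompactly on a $\mathrm{CAT}(0)$ cube complex \cite{HaW}, and is virtually compact special \cite{Ago}.
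\item[(b)] Every quasiconvex subgroup $H$ is separable, and some subgroup $U$ of finite index retracts onto $H\cap U$ \cite{HW}.
\item[(c)] Every product of finitely many quasiconvex subgroups is separable \cite{Min}.
\item[(d)] Every subgroup of finite index is conjugacy separable \cite{MZ}.
\item[(e)] The group $\hD$ does not contain $\hZ^2$. If $C,C'$ are maximal cyclic subgroups of $\Delta$ and $\lambda\in\hD$ satisfies $\cl C\cap\lambda\cl{C'}\lambda\inv\neq1$, then $\lambda\in\cl C\Delta$ \cite[Theorem D and Section 3]{WZ}.
\item[(f)] Every injective endomorphism of $\Delta$ is surjective \cite{Sel}.
\end{enumerate}
\end{loanthm}

Part (e) uses that the closures of a malnormal family of quasiconvex subgroups again form a malnormal family. Part (f) holds for all non-cyclic, freely indecomposable, torsion-free hyperbolic groups. By (b), the closure of an infinite cyclic subgroup is isomorphic to $\hZ$.

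We fix a word metric on $\Delta$. The following are standard consequences of the local-to-global principle for quasi-geodesics, see \cite{Ols,Git}.

\begin{lemma}\label{lem:broken}
Let $\Delta$ be a torsion-free hyperbolic group.
\begin{enumerate}
\item[(a)] Consider finitely many triples $(c,\delta,c')$ in which $c$ does not commute with $\delta c'\delta\inv$. There are $M,\kappa>0$ such that $c_1^{k_1}\delta_1c_2^{k_2}\cdots\delta_{r-1}c_r^{k_r}$ has length at least $\kappa\sum|k_j|$, whenever all $(c_j,\delta_j,c_{j+1})$ are among these triples and all $|k_j|\geq M$.
\item[(b)] If $H$ is quasiconvex and $x\neq1$ satisfies $H\cap\gen x=1$, then for some $M\geq1$ the natural map $H*\gen{x^M}\to\Delta$ is a quasi-isometric embedding.
\end{enumerate}
\end{lemma}

Separability of products allows us to approximate solutions of certain equations. The argument is close to one in \cite{Min2}.

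\begin{lemma}\label{lem:approx}
Let $H_1,\dots,H_r$ be quasiconvex subgroups of a hyperbolic free-by-cyclic group $\Delta$, and let $\delta_0,\dots,\delta_r\in\Delta$. Every solution of $\delta_0h_1\delta_1\cdots h_r\delta_r=1$ with $h_i\in\cl{H_i}$ is a limit of solutions with $h_i\in H_i$.
\end{lemma}
\begin{proof}
Let $U$ be a normal subgroup of finite index and choose $k_i\in H_i\cap h_i\cl U$. Then $h_i\in k_i\cl{H_i\cap U}$, so $1$ lies in the closure of
\[\delta_0k_1(H_1\cap U)\delta_1\cdots k_r(H_r\cap U)\delta_r.\]
This set is a translate of a product of quasiconvex subgroups. By Theorem \ref{thm:facts}(c) it contains $1$, which gives a solution congruent to the given one modulo $\cl U$.
\end{proof}

\subsection{Automorphisms of free groups}

\begin{loanthm}[\cite{LL}]\label{thm:LL}
For every $\alpha\in\Aut(F)$ there is $n\geq1$ such that, for every $v\in F$, the sequence $(\alpha^{nk}(v))_{k\geq0}$ converges in $F\cup\partial F$.
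\end{loanthm}

If the outer class of $\alpha$ is atoroidal and $v\neq1$, the limit lies in $\partial F$.

\begin{loanthm}[\cite{BH}, see also \cite{FM}]\label{thm:tt}
Let $A\neq1$ be a free group of finite rank and $\alpha\in\Aut(A)$. After replacing $\alpha$ by a positive power, the following exist:
\begin{itemize}
\item a minimal metric simplicial $A$-tree $T$ with at least one edge, whose edge stabilisers are trivial and whose vertex stabilisers are trivial or proper free factors;
\item a map $h:T\to T$ sending vertices to vertices, with $h(vp)=\alpha(v)h(p)$ for $v\in A$ and $p\in T$.
\end{itemize}
They can be chosen such that one of the following holds.
\begin{enumerate}
\item[(i)] The tree $T$ has one orbit of edges and $h$ is an isometry.
\item[(ii)] For some $\Lambda>1$, every iterate $h^n$ maps every edge homothetically onto a segment, with ratio $\Lambda^n$. For all edges $e,e'$, the interior of $h(e)$ contains a translate of $e'$.
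\end{enumerate}
\end{loanthm}

This is the usual tree form of relative train tracks. One lifts a relative train track map to the universal cover and collapses everything below the top stratum, which leaves an irreducible transition matrix. One then collapses all but one of its cyclic classes and passes to a power.

\section{Strategy for the Main Result}\label{sec:strategy}

Theorem \ref{thm:main} is a consequence of the following statement. Limits of morphisms are taken pointwise in the profinite topology.

\begin{theorem}\label{thm:rigid}
Let $\Gamma=F\rtimes\gen t$ and $\Delta=F'\rtimes\gen{t'}$ be free-by-cyclic groups with $\Gamma$ hyperbolic. Let $\Phi:\hG\to\hD$ be an isomorphism of profinite groups with $\Phi(\hF)=\widehat{F'}$. Then there is $\lambda\in\hD$ such that $\gamma\mapsto\lambda\Phi(\gamma)\lambda\inv$ is a limit of isomorphisms $\psi_j:\Gamma\to\Delta$ with $\psi_j(F)=F'$.

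If $\Phi(\gamma_0)\in\Delta$ for some non-trivial $\gamma_0\in\Gamma$, then we can take $\lambda=1$ and $\psi_j(\gamma_0)=\Phi(\gamma_0)$ for all $j$.
\end{theorem}

Under these hypotheses $\Delta$ is hyperbolic too, as was observed in \cite{HK}. Otherwise, an element of non-zero degree would commute with a non-trivial element of $F'$. These two elements would generate a closed subgroup $\hZ^2$ of $\hD\cong\hG$, contradicting Theorem \ref{thm:facts}(e).

\begin{convention}
In the rest of the paper $\Gamma$, $\Delta$ and $\Phi$ are as in Theorem \ref{thm:rigid}, and $\mu\in\hZ^\times$ is the unit with $\deg\circ\,\Phi=\mu\deg$.
\end{convention}

\begin{definition}
Let $\E$ be the abstract subgroup of $\hD$ generated by all $c^n$ with $c\in\Delta$ and $n\in\hZ$. Let $\Omega$ be the set of cosets $\hD/\E$. The group $\Gamma$ acts on $\Omega$ through $\Phi$.
\end{definition}

\begin{definition}
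An element $\gamma\in\Gamma$ of positive degree is \textbf{essential} if there are $n\geq1$ and $v_1,v_2\in F$ such that the sequences $\gamma^{nk}v_i\gamma^{-nk}$ converge to two distinct points of $\partial F$ as $k\to\infty$.
\end{definition}

The proof consists of finding a point of $\Omega$ that is fixed by $\Gamma$. In Section \ref{sec:exp} we show that morphisms to $\E$ can be approximated by morphisms to $\Delta$, so such a point gives the maps $\psi_j$. In Section \ref{sec:ind} we use Lefschetz numbers to show that every essential element fixes exactly one point. In Section \ref{sec:pairs} we prove that a semigroup of essential elements has a common fixed point, by working in a well-chosen virtually abelian quotient of $\Delta$. Train tracks provide enough such semigroups, and in Section \ref{sec:global} we combine their fixed points.

We first derive the consequences of Theorem \ref{thm:rigid}.

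\begin{corollary}\label{cor:limit}
Let $f,g\in\Out(F)$ with $f$ atoroidal. Every $\varphi\in\Out(\hF)$ with $\varphi f\varphi\inv=g$ is a limit of elements of $\Out(F)$ that conjugate $f$ to $g$. In particular, the centraliser of $f$ in $\Out(\hF)$ is the closure of its centraliser in $\Out(F)$.
\end{corollary}
\begin{proof}
Use representatives of $f$ and $g$ to form $\Gamma=F\rtimes\gen t$ and $\Delta=F\rtimes\gen{t'}$. A representative of $\varphi$ extends to an isomorphism $\Phi:\hG\to\hD$ with $\Phi(t)=ut'$ for some $u\in\hF$, so $\mu=1$. The maps $\psi_j$ of Theorem \ref{thm:rigid} preserve the degree up to sign, and hence preserve it for large $j$. Their restrictions to $F$ then conjugate $f$ to $g$. In $\Out(\hF)$ these restrictions converge to $g^\theta\varphi$, where $\theta=\deg\lambda$. It remains to multiply them by $g^{-\theta_j}$, for integers $\theta_j$ converging to $\theta$.
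\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $f$ and $g$ are conjugate in every $\Out(F/K_n)$, then by compactness they are conjugate in $\Out(\hF)$. By Corollary \ref{cor:limit} they are conjugate in $\Out(F)$.

For two automorphisms that are conjugate in every $\Aut(F/K_n)$, the same construction gives $\Phi$ with $\Phi(t)=t'$. The last part of Theorem \ref{thm:rigid} gives an isomorphism $\psi$ with $\psi(t)=t'$, and its restriction to $F$ is a conjugator.
\end{proof}

\begin{corollary}
Let $\Gamma$ be a hyperbolic free-by-cyclic group with first Betti number one. Every free-by-cyclic group $\Delta$ with $\hD\cong\hG$ is isomorphic to $\Gamma$.
\end{corollary}
\begin{proof}
The first Betti number of $\Delta$ is also one. So $\hF$ and $\widehat{F'}$ are the kernels of the maps from $\hG$ and $\hD$ to their largest torsion-free abelian quotients, and Theorem \ref{thm:rigid} applies to any isomorphism $\hG\to\hD$.
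\end{proof}

The next example shows why the group $\E$ appears.

\begin{example}
Let $\alpha\in\Aut(A)$ have atoroidal outer class, and let $t$ act on $F=A*A$ by $\alpha*\alpha$. Then $\Gamma=\Delta$ is a hyperbolic amalgam of two copies of $A\rtimes\gen t$ over $\gen t$. For $\theta\in\hZ$, let $\Phi$ be the identity on the first copy and conjugation by $t^\theta$ on the second. Then $\Phi(\Gamma)\subset\E$, and $\Phi$ is the limit of the Dehn twists obtained by replacing $\theta$ with nearby integers.
\end{example}

\section{Profinite exponents}\label{sec:exp}

The group $\E$ resembles Lyndon's groups with parametric exponents \cite{Lyn}. In this section we prove that it has the following two properties.

\begin{proposition}\label{prop:E}\leavevmode
\begin{enumerate}
\item[(a)] Let $B\leq\hZ$ be a subgroup containing $\ZZ$, and let $\E_B$ be generated by all $c^n$ with $c\in\Delta$ and $n\in B$. For every morphism $\rho:B\to\ZZ$ that is the identity on $\ZZ$, the rule $c^n\mapsto c^{\rho(n)}$ defines a morphism $\rho_*:\E_B\to\Delta$.
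\item[(b)] For $\delta\in\Delta\setminus\{1\}$ and $\nu\in\hZ^\times$, the only point of $\Omega$ fixed by $\delta^\nu$ is $\E$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) We show by induction on $r$ that a relation $c_1^{n_1}\cdots c_r^{n_r}\delta=1$, with $c_i,\delta\in\Delta$ and $n_i\in B$, remains true when every $n_i$ is replaced by $\rho(n_i)$. If a factor has $c_i=1$ or $n_i\in\ZZ$, we move it to the right, conjugating the later $c_j$, and absorb it in $\delta$. If $c_i$ and $c_{i+1}$ commute, they are powers of a single element and we merge the two factors. Both operations lower $r$ and are compatible with the replacement.

Suppose that $r\geq1$ and that neither operation applies. By Lemma \ref{lem:approx}, the relation has integer solutions converging to $(n_1,\dots,n_r)$ in $\hZ^r$. As no $n_i$ is an integer, all their entries tend to infinity in absolute value. This contradicts Lemma \ref{lem:broken}(a).

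(b) Suppose that $a=\lambda\delta^\nu\lambda\inv$ lies in $\E$. We must show that $\lambda\in\E$, and we are free to conjugate $a$ by elements of $\E$. If $a$ is conjugate in $\E$ to some $c^n$ with $c\in\Delta$ and $n\in\hZ$, the claim follows from Theorem \ref{thm:facts}(e).

We show that the other case does not occur. In that case, we may assume that
\[a=c_1^{n_1}\delta_1\cdots c_r^{n_r}\delta_r,\qquad c_i,\delta_i\in\Delta,\]
with $r\geq1$ minimal among all conjugates of $a$ in $\E$. Then no $n_i$ is an integer. Also $c_i$ does not commute with $\delta_ic_{i+1}\delta_i\inv$, indices being read modulo $r$. Indeed, for $r\geq2$ we could otherwise merge two factors, and for $r=1$ the elements $c_1$ and $\delta_1$ would lie in one cyclic group.

Let $M$ be given by Lemma \ref{lem:broken}(a) for the triples $(c_i,\delta_i,c_{i+1})$ and $(c_{i+1},\delta_i\inv,c_i)$. Since $n_i\notin\ZZ$, for a sufficiently divisible $N$ there are integers $m_i\equiv n_i \bmod N$ with $M\leq m_i\leq N-M$. Consider a graph with vertices $p_i,q_i$ for $1\leq i\leq r$. It has two edges from $p_i$ to $q_i$, labelled $c_i^{m_i}$ and $c_i^{m_i-N}$, and an edge from $q_i$ to $p_{i+1}$, labelled $\delta_i$. Apart from possibly a letter $\delta_i^{\pm1}$ at either end, every reduced path reads a word as in Lemma \ref{lem:broken}(a). So the labels embed the fundamental group of the graph as a quasiconvex subgroup $H\leq\Delta$.

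A basis of $H^{\mathrm{ab}}$ is given by the loop $b_0$ reading $c_1^{m_1}\delta_1\cdots c_r^{m_r}\delta_r$ and the loops $b_i$ reading $c_i^N$. The element $a$ is the image of an element $\tilde a\in\widehat H$ whose class in $H^{\mathrm{ab}}\otimes\hZ$ is
\[[\tilde a]=b_0+\sum_{i=1}^r\frac{n_i-m_i}{N}\,b_i .\]
Take $U$ as in Theorem \ref{thm:facts}(b), and let $\chi:\cl U\to H^{\mathrm{ab}}\otimes\hZ$ be induced by the retraction. For a suitable $e\geq1$ we have $a^e\in\cl U$ and $\chi(a^e)=e[\tilde a]$.

Since $\hD=\cl U\Delta$, the element $a^e$ is conjugate under $\cl U$ to $w^\nu$ for some $w\in\Delta$. As $\nu$ is a unit, $w$ lies in $U$. Hence $e[\tilde a]=\nu\chi(w)$ with $\chi(w)$ integral. Recall that $\hZ/\ZZ$ is torsion-free. The coefficient of $b_0$ now shows that $\nu\in\ZZ$, and then the coefficient of $b_1$ shows that $n_1\in\ZZ$. This is a contradiction.
\end{proof}

We will need one more consequence of Lemma \ref{lem:approx}.

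\begin{lemma}\label{lem:corner}
Let $H\leq\Delta$ be quasiconvex and let $x\in\Delta\setminus\{1\}$ be such that $H*\gen x\to\Delta$ is a quasi-isometric embedding. Let $w=hx^\theta h'$ with $h,h'\in\cl H$ and $\theta\in\hZ\setminus\{0\}$. If $w\in\E$, then $h\in\E$. If $w\in\Delta$, then $h\in H$.
\end{lemma}
\begin{proof}
Write $w=\delta_0c_1^{n_1}\delta_1\cdots c_r^{n_r}\delta_r$ with $c_i,\delta_i\in\Delta$, taking $r=0$ if $w\in\Delta$. Lemma \ref{lem:approx} gives equalities
\[h_jx^{\theta_j}h_j'=\delta_0c_1^{n_{1,j}}\delta_1\cdots c_r^{n_{r,j}}\delta_r\]
in $\Delta$, where $h_j,h_j'\in H$, the exponents are integers, and all terms converge to the given ones. For large $j$ we have $\theta_j\neq0$, so the left hand side spells a geodesic of $H*\gen x$ passing through $h_j$. By the Morse lemma and the thinness of polygons, $h_j$ lies at bounded distance from the path spelled by the right hand side.

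If $r=0$, then $h_j$ takes finitely many values, so $h\in H$. If $r\geq1$, then along a subsequence
\[h_j=\delta_0c_1^{n_{1,j}}\cdots\delta_{i-1}c_i^{k_j}\epsilon,\]
where $i$ and $\epsilon\in\Delta$ are fixed and the integers $k_j$ converge in $\hZ$. The limit $h$ lies in $\E$.
\end{proof}

\section{Comparing the indices}\label{sec:ind}

In this section we prove the following.

\begin{proposition}\label{prop:match}
There is a finite set $S\subset\Delta$ of elements of degree one with the following property. For every essential $\gamma\in\Gamma$, some positive power of $\Phi(\gamma)$ is conjugate in $\hD$ to $z^\mu$, where $z$ is a non-empty product of elements of $S$.
\end{proposition}

The idea of matching periodic orbits through Lefschetz numbers of finite covers and conjugacy separability is due to Liu \cite{Liu}, and was applied to free-by-cyclic groups in \cite{HK}. We give a direct account of what we need. The definitions and lemmas below are stated for $\Gamma$, and hold equally for $\Delta$.

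Let $R$ be the Cayley tree of $F$ for a basis, with its edges oriented $F$-invariantly. The group $\Gamma$ acts on the vertices by $\gamma*v=\gamma vt^{-\deg\gamma}$, extending the action of $F$. The map $v\mapsto\gamma*v$ is at bounded distance from the automorphism $v\mapsto\gamma v\gamma\inv$. We obtain an action of $\Gamma$ on the cellular chains of $R$, in which an edge is sent to the geodesic between the images of its endpoints. For cells $c,c'$, we write $(\gamma c,c')$ for the coefficient of $c'$ in $\gamma c$.

Let $\gamma\notin F$. Then $v\mapsto v\inv\gamma v$ is injective on $F$, so only finitely many vertices are moved by less than any given distance. The sums in the next definition are therefore finite.

\begin{definition}
The \textbf{index} of $\gamma\in\Gamma\setminus F$ is
\[\ind(\gamma)=\sum_{v\text{ vertex}}(\gamma v,v)-\sum_{e\text{ edge}}(\gamma e,e).\]
It is invariant under conjugation by $F$. We put $I(\gamma)=\ind(\gamma)+\ind(\gamma\inv)$.
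\end{definition}

\begin{lemma}\label{lem:positive}
There is a finite set $S$ of elements of degree one such that every $\gamma$ of degree $m\geq1$ with $I(\gamma)\neq0$ is conjugate under $F$ to a product of $m$ elements of $S$.
\end{lemma}
\begin{proof}
Choose representatives for the finitely many $F$-orbits of cells. Let $S_\pm$ be the finite set of all $s\in Ft^{\pm1}$ such that $(sc,c')\neq0$ for some representatives $c,c'$.

Suppose that $\beta$ has degree $m\geq1$ and that $(\beta c,c')\neq0$ for two representatives. Write $\beta=\beta't$ and expand $tc$. Some cell $uc''$ occurring in it, with $u\in F$ and $c''$ a representative, satisfies $(\beta'uc'',c')\neq0$. So $\beta=(\beta'u)(u\inv t)$ with $u\inv t\in S_+$. In degree zero, $(\beta c,c')\neq0$ forces $\beta=1$. By induction, $\beta$ is a product of $m$ elements of $S_+$.

If $\ind(\gamma)\neq0$, this applies to some $F$-conjugate of $\gamma$. The same argument for $t\inv$ shows that $S=S_+\cup S_-\inv$ has the required property.
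\end{proof}

\begin{lemma}\label{lem:lefschetz}
Let $K\leq F$ have finite index and be normal in $\Gamma$. Let $\gamma\notin F$, and let $P$ be the matrix of conjugation by $\gamma$ on $K^{\mathrm{ab}}$. Then
\[2-\tr(P+P\inv)=\sum_\beta I(\beta),\]
where $\beta$ runs over representatives of the $K$-conjugacy classes in the coset $K\gamma$.
\end{lemma}
\begin{proof}
The element $\gamma$ acts on the chains of the finite graph $K\backslash R$, inducing the identity on $H_0$ and $P$ on $H_1$. Its trace on the chains of a given dimension is the sum of $(\beta c,c)$ over the $K$-orbits of pairs $(\beta,c)$ with $\beta\in K\gamma$. Since $K$ acts freely on $K\gamma$ by conjugation, the Hopf trace formula gives $1-\tr P=\sum_\beta\ind(\beta)$. We add the same formula for $\gamma\inv$.
\end{proof}

The next lemma is a form of the well-known relation between indices and attracting fixed points, compare \cite{GJLL}.

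\begin{lemma}\label{lem:sinks}
Let $\gamma\notin F$. If $p$ distinct points of $\partial F$ are limits of sequences $(\gamma^kv\gamma^{-k})_{k\geq0}$ with $v\in F$, then $\ind(\gamma)\leq1-p$.
\end{lemma}
\begin{proof}
We say that a vertex $v$ with $\gamma*v\neq v$ points to the first edge of the geodesic $[v,\gamma*v]$. Let $\pi(e)$ be the number of endpoints of $e$ that point to $e$. Checking on which side of $e$ the images of its endpoints lie gives $(\gamma e,e)=1-\pi(e)$.

Let $Y$ be a finite subtree containing $1$, all fixed vertices and all edges with $\pi(e)\neq1$. Since $Y$ has one more vertex than it has edges,
\[\ind(\gamma)=1-\#\{\text{vertices of }Y\text{ pointing to an edge outside }Y\}.\]

Suppose that $\gamma^kv\gamma^{-k}\to\xi$, and let $v_k$ be the projection of $\gamma^kv\gamma^{-k}$ to the ray $[1,\xi)$. Conjugation by $\gamma$ is a quasi-isometry fixing $1$ and $\xi$, so there is a constant $B$ with $d(\gamma*v_k,v_{k+1})\leq B$ for all $k$. For large $k$ we have $v_k\notin Y$ and $d(v_k,\gamma*v_k)>2B$. Take such a $k$ for which $v_{k+1}$ lies further along the ray than $v_k$. Then $v_k$ points along the ray towards $\xi$.

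Every edge outside $Y$ has exactly one endpoint pointing to it. Walking back from $v_k$, we see that the last vertex of the ray in $Y$ points along the ray as well. If $Y$ is so large that the $p$ rays leave it through distinct edges, we obtain $p$ distinct vertices that point out of $Y$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:match}]
Let $S$ be given by Lemma \ref{lem:positive} for $\Delta$. Replace $\gamma$ by a positive power such that Lemma \ref{lem:sinks} applies to $\gamma$ with $p=2$ and, using Theorem \ref{thm:LL}, to $\gamma\inv$ with $p=1$. Then $I(\gamma)<0$. Put $m=\deg\gamma$ and $y=\Phi(\gamma)^{1/\mu}$, so that $\deg y=m$.

By Lemma \ref{lem:positive}, only finitely many $F$-conjugacy classes of degree $m$ have $I\neq0$. Two elements of degree $m$ are conjugate under $F$ exactly when they are conjugate in $F\gen\gamma$, and this group is conjugacy separable by Theorem \ref{thm:facts}(d). So for large $n$, every element of $K_n\gamma$ with $I\neq0$ is $F$-conjugate to $\gamma$. The sum in Lemma \ref{lem:lefschetz} for $K_n\gamma$ is therefore non-zero.

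Let $K_n'\leq F'$ be defined like $K_n$, so that $\Phi(\cl{K_n})=\cl{K_n'}$. Choose $\beta\in\Delta\cap\cl{K_n'}\,y$. Let $P$ and $Q$ be the matrices of $\gamma$ and $\beta$ on the abelianisations of $K_n$ and $K_n'$. The element $y$ acts on the abelianisation of $\cl{K_n'}$ by $Q$, so $\Phi$ conjugates $P$ to $Q^\mu$ over $\hZ$. By Lemmas \ref{lem:trace} and \ref{lem:lefschetz}, the coset $K_n'\beta\subset\cl{K_n'}\,y$ contains an element with $I\neq0$.

This element is $F'$-conjugate to one of the finitely many products of $m$ elements of $S$. One product $z$ occurs for infinitely many $n$. By compactness $y$ is conjugate to $z$ in $\hD$, so $\Phi(\gamma)$ is conjugate to $z^\mu$.
\end{proof}

\begin{corollary}\label{cor:unique}
Every essential element of $\Gamma$ fixes exactly one point of $\Omega$.
\end{corollary}
\begin{proof}
By Propositions \ref{prop:match} and \ref{prop:E}(b), some positive power of the element has exactly one fixed point. The element commutes with that power, and so fixes this point and no other.
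\end{proof}

\section{Pairs of elements}\label{sec:pairs}

This section is devoted to the following statement.

\begin{proposition}\label{prop:pairs}
Let $S\subset\Delta$ be a finite set of elements of degree one. For $i=1,2$, let $a_i=\lambda_ix_i^\mu\lambda_i\inv$, where $\lambda_i\in\hD$ and $x_i\in\Delta$ has positive degree. Suppose that for all $k_1,k_2\geq1$, some positive power of $a_1^{k_1}a_2^{k_2}$ is conjugate in $\hD$ to $z^\mu$, with $z$ a product of elements of $S$. Then $\lambda_1\E=\lambda_2\E$.
\end{proposition}

We argue by contradiction, and assume throughout this section that $\lambda_1\E\neq\lambda_2\E$. We will construct two integral cohomology classes of a finite index subgroup, which count the progress of a loop along the axes of $a_1$ and $a_2$. A loop $z$ with the homology class of $a_1^ka_2^k$ must follow these axes at full speed, and then has no time left to travel from one to the other. Classes that single out periodic orbits in finite covers also appear in \cite{Liu2}.

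Let $\Delta$ act on a cube complex as in Theorem \ref{thm:facts}(a), with base vertex $o$. We are free to replace $x_i$ by a positive power.

\begin{lemma}\label{lem:halfspace}
After such a replacement, there are halfspaces $\hs_i$ with stabilisers $H_i$ such that:
\begin{enumerate}
\item[(i)] $x_i^no\in\hs_i$ for all large $n$, and $x_i^{-n}o\notin\hs_i$ for all large $n$;
\item[(ii)] $H_i$ is quasiconvex and $H_i*\gen{x_i}\to\Delta$ is a quasi-isometric embedding;
\item[(iii)] $\lambda_i\cl{\gen{x_i}}\,\cl{H_i}$ is disjoint from $\lambda_j\E$ for $j\neq i$.
\end{enumerate}
\end{lemma}
\begin{proof}
A hyperplane that is crossed transversally by an axis of $x_i$ bounds a halfspace satisfying (i). Its stabiliser is quasiconvex, and meets $\gen{x_i}$ trivially by (i). Lemma \ref{lem:broken}(b) then gives (ii).

At most one $\theta\in\hZ$ has the property that $\lambda_ix_i^\theta\cl{H_i}$ meets $\lambda_j\E$. Indeed, suppose that $\lambda_ix_i^\theta h$ and $\lambda_ix_i^{\theta'}h'$ both lie in $\lambda_j\E$, with $\theta\neq\theta'$. Then $h\inv x_i^{\theta'-\theta}h'\in\E$. Lemma \ref{lem:corner} gives $h\in\E$, and so $\lambda_i\in\lambda_j\E$, contrary to our assumption.

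If such a $\theta$ exists, we replace $(x_i,\hs_i)$ by $(x_i^2,\hs_i)$ when $\theta\notin2\hZ$, and by $(x_i^2,x_i\hs_i)$ when $\theta\in2\hZ$. This preserves (i) and (ii) and achieves (iii).
\end{proof}

\begin{definition}
A \textbf{wall} of type $i$ is a coset $\delta H_i$ with $\delta\in\Delta$, together with the label $i$. Its halfspace is $\delta\hs_i$. A \textbf{ladder} is a set of walls of the form $\{\delta x_i^nH_i\mid n\in\ZZ\}$, all of type $i$.
\end{definition}

By the normal form in $H_i*\gen{x_i}$, two distinct walls lie in at most one common ladder. For $\lambda\in\hD$, let $\M(\lambda)$ be the set of walls $\delta H_i$, of either type, such that
\[\lambda\delta\in\lambda_i\cl{\gen{x_i}}\,\cl{H_i}.\]

\begin{lemma}\label{lem:pattern}
If $\M(\lambda)$ contains two walls of the same type, then it is a ladder.
\end{lemma}
\begin{proof}
Let the walls be $\delta H_i\neq\delta'H_i$. Write $\lambda\delta=\lambda_ix_i^\theta h$ and $\lambda\delta'=\lambda_ix_i^{\theta'}h'$ with $h,h'\in\cl{H_i}$. Then $\delta\inv\delta'=h\inv x_i^{\theta'-\theta}h'$, and $\theta\neq\theta'$ because $H_i$ is separable. By Lemma \ref{lem:corner} we have $h\in H_i$, so we may assume that $\lambda\delta\in\lambda_i\cl{\gen{x_i}}$.

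As $\gen{x_i}H_i$ is separable, the walls of type $i$ in $\M(\lambda)$ are exactly the $\delta x_i^nH_i$. As $\lambda\Delta\subset\lambda_i\E$, Lemma \ref{lem:halfspace}(iii) shows that there are no walls of the other type.
\end{proof}

We now transfer this to a finite quotient. For a normal subgroup $U$ of finite index in $\Delta$, call a wall $\delta H_i$ \textbf{$U$-marked} if $\delta\in\lambda_i\cl{\gen{x_i}}\,\cl{H_i}\,\cl U$. The set of $U$-marked walls is invariant under $U$. A wall is \textbf{$r$-near} $g\in\Delta$ if the coset meets the ball of radius $r$ around $g$.

\begin{lemma}\label{lem:finite}
For every $r$ there is a normal subgroup $U$ of finite index with the following property. If a set of $U$-marked walls is $r$-near a single element $g\in\Delta$ and contains two walls of the same type, then it is contained in a ladder.
\end{lemma}
\begin{proof}
Consider a set $\mathcal W$ of walls $r$-near $1$ that contains two walls of the same type and is not contained in a ladder. Let $Z_U$ be the set of $\lambda\in\hD$ such that $\lambda\delta\in\lambda_i\cl{\gen{x_i}}\,\cl{H_i}\,\cl U$ for every wall $\delta H_i\in\mathcal W$. These sets are compact and shrink with $U$. Their intersection is empty by Lemma \ref{lem:pattern}, so one of them is empty.

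There are only finitely many sets $\mathcal W$, so one subgroup $U$ works for all of them. If the walls of $g\mathcal W$ were all $U$-marked, then $g$ would lie in $Z_U$.
\end{proof}

Consider a sequence $(g_n)_{n\in\ZZ}$ in $\Delta$ with $g_{n-1}\inv g_n\in S$ for all $n$. Since the degree increases by one at each step, it is a quasi-geodesic with constants that depend only on $S$. Fix $D$ such that, for all $g\in\Delta$ and $s\in S\cup\{x_1,x_2\}$, every wall whose halfspace separates $go$ from $gso$ is $D$-near $g$. We give a wall of type $i$ the \textbf{weight} $\deg x_i$.

\begin{lemma}\label{lem:weight}
There is a constant $C$ such that the following holds for every such sequence and all $n\leq n'$. Let $\mathcal W$ be a set of walls, each of which is $D$-near one of $g_n,\dots,g_{n'}$. If $\mathcal W$ has at most two elements or is contained in a ladder, then its total weight is at most $n'-n+C$.
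\end{lemma}
\begin{proof}
The first case is clear. In the second case, let $\delta x_i^jH_i$ and $\delta x_i^{j'}H_i$ be the extreme walls of $\mathcal W$, with $j<j'$. The total weight is at most $(j'-j+1)\deg x_i$.

The path $g_n,\dots,g_{n'}$ passes $D$-close to points $\delta x_i^jh$ and $\delta x_i^{j'}h'$ with $h,h'\in H_i$. In the coset $\delta(H_i*\gen{x_i})$, a geodesic between these points runs through $\delta x_i^j$ and $\delta x_i^{j'}$. By Lemma \ref{lem:halfspace}(ii) and the Morse lemma, the path passes within a uniform distance of both. Comparing degrees shows that $(j'-j)\deg x_i$ is at most $n'-n$ plus a uniform constant.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:pairs}]
Fix an integer $L>C$. Choose $r$ larger than $D+2L\max_{s\in S}|s|$ and than the lengths of $x_1$ and $x_2$, and let $U$ be given by Lemma \ref{lem:finite}. For vertices $p,q$ of the cube complex, put
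\[\omega_i(p,q)=\sum\big(\mathbf 1_{\delta\hs_i}(q)-\mathbf 1_{\delta\hs_i}(p)\big),\]
where the sum runs over the $U$-marked walls $\delta H_i$ of type $i$. This expression is additive and $U$-invariant. Hence $\omega_i(u)=\omega_i(p,up)$ does not depend on $p$ and defines a morphism $U\to\ZZ$, which extends to $\cl U\to\hZ$.

We first evaluate these morphisms. Let $k=[\Delta:U]$ and choose $\delta_i\in\Delta\cap\lambda_i\cl U$. All walls of the ladder $\{\delta_ix_i^nH_i\}$ are $U$-marked, and two of them are $r$-near any given element $g=\delta_ix_i^n$. By Lemma \ref{lem:finite}, this ladder contains every $U$-marked wall whose halfspace separates $go$ from $gx_io$. By Lemma \ref{lem:halfspace}(i), we get $\omega_i(go,gx_io)=1$, and $\omega_j(go,gx_io)=0$ for $j\neq i$. As $a_i^k$ is conjugate under $\cl U$ to $(\delta_ix_i^k\delta_i\inv)^\mu$, it follows that
\[\omega_1(a_1^ka_2^k)=\omega_2(a_1^ka_2^k)=\mu k.\]

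By hypothesis and since $\hD=\cl U\Delta$, some power $(a_1^ka_2^k)^e$ with $e\geq1$ is conjugate under $\cl U$ to $z^\mu$, where $z=g_0s_1\cdots s_lg_0\inv$ with $g_0\in\Delta$ and $s_n\in S$. Since $\mu$ is a unit, $z$ lies in $U$ and
\begin{equation}\label{eq:values}
\omega_1(z)=\omega_2(z)=ek,\qquad l=\deg z=ek(\deg x_1+\deg x_2).
\end{equation}
Put $g_n=g_0s_1\cdots s_n$ for $0\leq n\leq l$, and extend this sequence by $g_{n+l}=zg_n$.

Let $\mathcal K$ be the set of $U$-marked walls that have an infinite $\gen z$-orbit and whose halfspace separates $g_no$ from $g_{n+1}o$ for some $n$. It consists of finitely many $\gen z$-orbits. Group the terms of $\omega_i(g_0o,zg_0o)$ by $\gen z$-orbits. The sum over each orbit telescopes: it is at most $1$ for an orbit in $\mathcal K$, and $0$ for every other orbit. By \eqref{eq:values}, the set $\mathcal K$ contains walls of both types, and
\begin{equation}\label{eq:lower}
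\text{the total weight of }\mathcal K/\gen z\text{ is at least }l.
\end{equation}

For every $W\in\mathcal K$, choose a time $\tau(W)$ such that $W$ is $D$-near $g_{\tau(W)}$, in such a way that $\tau(zW)=\tau(W)+l$. Order $\mathcal K$ by time, and cut it into clusters at every gap of length greater than $L$. Three consecutive walls of a cluster are $r$-near a single $g_n$, and two of them have the same type. So they lie in a ladder by Lemma \ref{lem:finite}. Two distinct walls lie in at most one ladder, so every cluster with at least three walls is contained in a ladder.

Since $\mathcal K$ contains both types, it is not a single cluster. Hence there are gaps, and by periodicity all clusters are finite. Suppose that there are $p\geq1$ clusters in one period, occupying time intervals of lengths $l_1,\dots,l_p$. Then $l_1+\dots+l_p\leq l-pL$. By Lemma \ref{lem:weight}, the total weight of $\mathcal K/\gen z$ is at most
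\[l_1+\dots+l_p+pC\leq l-p(L-C)<l.\]
This contradicts \eqref{eq:lower}.
\end{proof}

\begin{corollary}\label{cor:semigroup}
All elements of a subsemigroup of $\Gamma$ that consists of essential elements have the same fixed point in $\Omega$.
\end{corollary}
\begin{proof}
Take two elements of the semigroup. By Proposition \ref{prop:match}, the images under $\Phi$ of suitable positive powers have the form $a_i=\lambda_ix_i^\mu\lambda_i\inv$. The same proposition verifies the hypothesis of Proposition \ref{prop:pairs}, since $a_1^{k_1}a_2^{k_2}$ is again the image of an element of the semigroup. The fixed points $\lambda_1\E$ and $\lambda_2\E$ are therefore equal.
\end{proof}

\section{A global fixed point}\label{sec:global}

In this section we finish the proof of Theorem \ref{thm:rigid}, using the case $A=F$ of the following proposition.

\begin{proposition}\label{prop:global}
Let $A\neq1$ be a free factor of $F$ whose normaliser $N_\Gamma(A)$ is not contained in $F$. Then $N_\Gamma(A)$ fixes a point of $\Omega$.
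\end{proposition}

We use induction on the rank of $A$. Since $A$ is its own normaliser in $F$, the quotient $N_\Gamma(A)/A$ is infinite cyclic. Choose $s\in N_\Gamma(A)$ of positive degree such that conjugation by $s$ is represented by a map $h:T\to T$ as in Theorem \ref{thm:tt}.

For $\gamma=us^m$ with $u\in A$ and $m\geq0$, put $h_\gamma=u\circ h^m$. Then $h_{\gamma\beta}=h_\gamma h_\beta$, and $h_\gamma(vq)=\gamma v\gamma\inv h_\gamma(q)$ for $v\in A$ and $q\in T$. A direction at $q$ is the germ of a segment issuing from $q$. The maps $h_\gamma$ send directions to directions. We write $A_q$ for the stabiliser of $q$ in $A$.

\begin{lemma}\label{lem:essential}
Let $\gamma=us^m$ with $m\geq1$, and suppose that $h_\gamma$ fixes a point $q$ and a direction $d$ at $q$. If $h_\gamma$ fixes a second direction at $q$, or if $A_q\neq1$, then $\gamma$ is essential.
\end{lemma}
\begin{proof}
Let $\alpha$ be conjugation by $\gamma$, so that $\alpha^n(v)q=h_\gamma^n(vq)$. Let $A(d)$ be the set of $v\in A$ such that $vq$ lies in the component of $T\setminus\{q\}$ determined by $d$.

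There is $v_1$ with $\alpha^n(v_1)\in A(d)$ for all $n\geq0$. In case (i) of Theorem \ref{thm:tt}, any element of $A(d)$ will do, and this set is non-empty by minimality. In case (ii), the iterates of a short segment in the direction $d$ form an increasing family of segments. One of them contains a point $v_1q\neq q$, and this $v_1$ works.

There is also $v_2\neq1$ with $\alpha^n(v_2)\notin A(d)$ for all $n\geq0$. We obtain it in the same way from the second direction, or as a non-trivial element of $A_q$.

Edge stabilisers are trivial, so for a fixed $b\in A$ only finitely many translates of $[q,bq]$ contain the germ $d$. Hence only finitely many edges of a Cayley tree of $A$ join $A(d)$ to its complement. The limits of the two orbits provided by Theorem \ref{thm:LL} are therefore distinct points of $\partial A\subset\partial F$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:global}]
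For edges $e,e'$, say that $\gamma$ stretches $e$ over $e'$ if $h_\gamma(e)=e'$ in case (i), or if the interior of $h_\gamma(e)$ contains $e'$ in case (ii). For all $e,e'$, some element of $As$ stretches $e$ over $e'$.

Let $\Sigma(e)$ be the semigroup of elements $us^m$ with $m\geq1$ that stretch $e$ over itself. For $\gamma\in\Sigma(e)$, the map $h_\gamma^2$ fixes an interior point of $e$ and both directions there. So $\gamma$ is essential by Lemma \ref{lem:essential}. By Corollary \ref{cor:semigroup}, the elements of $\Sigma(e)$ have a common unique fixed point $\eta(e)\in\Omega$.

We claim that
\begin{equation}\label{eq:equivariant}
e'\subset h_\gamma(e)\quad\Longrightarrow\quad\gamma\,\eta(e)=\eta(e').
\end{equation}
Choose $\beta\in As$ that stretches $e'$ over $e$. Then $\beta\gamma\in\Sigma(e)$ and $\gamma\beta\in\Sigma(e')$. These two elements are conjugate by $\gamma$, and the claim follows.

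Next we show that $\eta(e)=\eta(e')$ when $e$ and $e'$ share a vertex $q$. Let $d$ and $d'$ be their directions at $q$. There are finitely many $A$-orbits of directions at vertices, so some $h^m$ with $m\geq1$ induces an idempotent map on the set of these orbits. By \eqref{eq:equivariant}, we may replace $q,d,d'$ by their images under $h^m$, and $e,e'$ by the corresponding edges. There are then $\gamma,\gamma'\in As^m$ such that $h_\gamma$ fixes $d$ and $h_{\gamma'}$ fixes $d'$. Both maps fix $q$, so $\gamma'\gamma\inv\in A_q$. By \eqref{eq:equivariant}, $\gamma$ fixes $\eta(e)$ and $\gamma'$ fixes $\eta(e')$. We may assume that $d\neq d'$, and distinguish two cases.
\begin{itemize}
\item If $A_q=1$, then $\gamma=\gamma'$. This element is essential by Lemma \ref{lem:essential}, so $\eta(e)=\eta(e')$ by Corollary \ref{cor:unique}.
\item If $A_q\neq1$, then $\gamma$ and $\gamma'$ are both essential by Lemma \ref{lem:essential}. We have $\gamma A_q\gamma\inv\subset A_q$, and equality holds because both groups are free factors of the same rank. So $\gamma$ and $\gamma'$ lie in $N_\Gamma(A_q)$. As $A_q$ has smaller rank than $A$, this group has a fixed point by induction. By Corollary \ref{cor:unique}, that point equals both $\eta(e)$ and $\eta(e')$.
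\end{itemize}

Since $T$ is connected, $\eta$ is constant. By \eqref{eq:equivariant}, its value is fixed by $A\gen s$. This group contains essential elements, so it has no other fixed point. It is also normal in $N_\Gamma(A)$, so the point is fixed by $N_\Gamma(A)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
By Proposition \ref{prop:global}, the group $\Gamma$ fixes a point of $\Omega$. After composing $\Phi$ with an inner automorphism of $\hD$, we thus have $\Phi(\Gamma)\subset\E$. If $\Phi(\gamma_0)\in\Delta\setminus\{1\}$, then the fixed point is $\E$ by Proposition \ref{prop:E}(b), and no inner automorphism is needed. As $\Gamma$ is finitely generated, $\Phi(\Gamma)\subset\E_B$ for some finitely generated subgroup $B\leq\hZ$ containing $\ZZ$ and $\mu$.

Let $U$ be a normal subgroup of finite index in $\Delta$, so small that $U\cap F'$ maps trivially to $H_1(F';\ZZ/2\ZZ)$, and put $N=2[\Delta:U]$. Since $B/\ZZ$ is torsion-free, $1$ is part of a basis of $B$. So there is a morphism $\rho:B\to\ZZ$ that is the identity on $\ZZ$ and satisfies $\rho(n)\equiv n\bmod N$ for all $n\in B$. Define
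\[\psi=\rho_*\circ\Phi:\Gamma\to\Delta\]
using Proposition \ref{prop:E}(a). This morphism is congruent to $\Phi$ modulo $\cl U$, and agrees with $\Phi$ on every element that $\Phi$ sends into $\Delta$.

We have $\deg\circ\,\psi=\rho(\mu)\deg$, and $\rho(\mu)$ is odd. Hence $\psi\inv(F')=F$. By the choice of $U$, the subgroup $\psi(F)$ maps onto $H_1(F';\ZZ/2\ZZ)$. It is therefore free of rank at least that of $F'$, which equals the rank of $F$. As $F$ is Hopfian, $\psi$ is injective on $F$, and hence on $\Gamma$.

The same argument for $\Phi\inv$ gives an injective morphism $\psi':\Delta\to\Gamma$. By Theorem \ref{thm:facts}(f), the composition $\psi\circ\psi'$ is surjective. So $\psi$ is an isomorphism with $\psi(F)=F'$. Letting $U$ run through a cofinal decreasing sequence of subgroups gives the maps $\psi_j$.
\end{proof}

\end{document}
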